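\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cX}{{\cal X}}
\newcommand{\eps}{\epsilon}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\ep}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Local Density of States and a Finite Volume Criterion for Extended States of Random Unitary Band Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider time reversal invariant unitary band matrices on $\Z^d$, $d\geq3$, with independent uniform phases. We prove that the spectrum is almost surely purely absolutely continuous if, in one large cube, the local density of states has a controlled negative moment and depends little on distant phases. There is no small parameter and no assumption on transport. It follows that a metallic state with these two properties survives every small change of the model, and so cannot occur at a mobility edge. The results also apply to the Anderson model with Cauchy potential.
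\end{abstract}

\section{Introduction}

Whether a periodically driven quantum system is stable depends on the spectral type of its monodromy operator. For the driven ring of \cite{bb}, this operator is modelled by a random unitary band matrix. Joye \cite{j} wrote that matrix as a product $D_\omega S$ of random phases and a fixed unitary. For uniform phases he found a flat density of states, and obtained from a Thouless formula the value of the Lyapunov exponent and the singularity of the spectrum.

The same product makes sense on $\Z^d$. For $d\geq3$ one expects a transition from localized to extended states as $S$ varies \cite{aalr}. The density of states is flat for every $S$, so it does not see this transition, and there is no Thouless formula to decide the spectral type. The quantity that should see it is the {\em local} density of states, before averaging \cite{em}.

On the localized side there are robust tools. Localization is known at strong disorder \cite{fs,am,hjs}. It also follows from criteria that can be checked in one finite cube, at any disorder \cite{asfh}. These criteria show that the localized phase is open, and they give information on the mobility edge.

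The extended side is much less understood. On trees, absolutely continuous (a.c.) spectrum is stable under weak disorder \cite{k,asw}, and finite block criteria exist on hyperbolic lattices \cite{bo}. On $\Z^d$, a criterion in terms of infinite volume boundary values is given in \cite{jlw}. The recent preprint \cite{o1} obtains an interval of a.c.\ spectrum for the Anderson model at weak disorder, by an induction that starts from Fourier estimates for the free Laplacian. We know of no finite volume criterion for extended states on $\Z^d$. Nor do we know of a stability result away from the perturbative regime. In particular, it has not been excluded that a metal keeps all its properties up to and at the mobility edge and then disappears abruptly, as Mott proposed \cite{mo}.

The goal of this paper is to supply such a criterion, Theorem \ref{crit}, and the stability result that follows from it, Theorem \ref{stab}. The hypotheses concern only the local density of states at single sites. In particular they do not say that the system conducts like a $d$-dimensional medium. We have to derive this, and it is the main new step of the proof, Proposition \ref{start}. We do not prove the full conjecture that the transition is continuous. What remains open is stated after Corollary \ref{edge}.

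We attach leads to a sparse set of sites, in the manner of B\"uttiker \cite{bu}, and remove them scale by scale. Several tools have close antecedents. The formula for removing one lead and its effect on the mean energy appear in \cite{o2}. The use of a Laplacian made of squared amplitudes, its control through fourth moments of rows, and the clearing of defects by regularized projection weights appear in \cite{o1}. Our Lemmas \ref{rigid} and \ref{defect} are versions of these ideas. The analysis of elimination in random order by a matrix martingale is due to Kyng and Sachdeva \cite{ks}. We give complete proofs and use no result of \cite{o1,o2}.

Section 2 defines the model and Section 3 states the results. Section 4 studies the removal of leads, and Section 5 proves the criterion. Some technical proofs are in the Appendix.

\section{The Model}

Throughout, $d\geq3$, $|x|$ is the maximum norm, and $Q(x,n)=\{y:|y-x|\leq n\}$. The letter $C$ denotes constants that depend on $d$ only.

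For $W\geq2$, let $\cS_W$ be the set of unitaries $S$ on $l^2(\Z^d)$ such that
\begin{equation}
S_{xy}=S_{yx},\qquad |S_{xy}|\leq We^{-|x-y|/W},
\end{equation}
and such that any two nearest neighbours are joined by a path of at most $W$ steps along which $|S_{xy}|\geq1/W$. The symmetry expresses time reversal invariance. No periodicity is required. We study
\begin{equation}
U_\omega=D_\omega S,\qquad D_\omega=\mbox{diag}\{z_x\},
\end{equation}
where the $z_x$ are independent and uniform on the unit circle $S^1$.

\subsection{Open and Closed Sites}

Replacing $z_x$ by $0$ amounts to attaching a lead at $x$. We then call $x$ {\em open}, and otherwise {\em closed}. For a finite set $\cC$ of closed sites, put
\[
\zeta_\cC=D_\omega1_\cC,\qquad G^\cC=(1-\zeta_\cC S)^{-1},\qquad H^\cC=SG^\cC .
\]
Almost surely all these operators exist, since the relevant determinants are non zero polynomials in the phases. The matrix $H^\cC$ is symmetric, and its restriction to the open sites is unitary. Dropping the index $\cC$, we have
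\begin{equation}\label{ward}
G=1+\zeta H,\qquad H=S+SG\zeta S,\qquad G+G^*-1=G\,1_{\cC^c}G^*,
\end{equation}
and for $\cC'\subset\cC$,
\begin{equation}\label{res}
H^\cC=H^{\cC'}+H^{\cC'}\zeta_{\cC\setminus\cC'}H^\cC .
\end{equation}
If $A$ is a fixed contraction, then $2(1-w\zeta A)^{-1}-1$ has positive real part for $|w|<1$. Kolmogorov's inequality, polarization and rotation invariance give
\begin{equation}\label{frac}
\E\,|(1-\zeta A)^{-1}_{xy}|^{1/2}\leq C .
\end{equation}

\section{Local Density of States}

For a finite set $Q\ni x$, the reflection and transmission coefficients at $x$ are $r^Q_x=H^{Q\setminus\{x\}}_{xx}$ and $T^Q_x=1-|r_x^Q|^2$. By (\ref{res}), $G^Q_{xx}=(1-z_xr^Q_x)^{-1}$.

\medskip\noindent{\bf Definition:} {\em The local density of states in $Q$ is}
\begin{equation}\label{ldos}
\rho^Q_x=2\,\mbox{Re}\,G^Q_{xx}-1=\frac{1-|r^Q_x|^2}{|1-z_xr^Q_x|^2}.
\end{equation}
When $Q=Q(x,n)$ we write $r^n_x$, $T^n_x$, $\rho^n_x$. Averaging a bounded holomorphic function over a phase sets that phase to zero. Hence $r^Q_x$ is a martingale in $Q$. We call its limit $r_x$, and define $\rho_x$ from $r_x$ by (\ref{ldos}).

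The Schur functions $w\mapsto r^n_x(wz)$ converge in the disc to the function $r(w)$ defined by $(1-wU_\omega)^{-1}_{xx}=(1-wz_xr(w))^{-1}$. Their boundary values converge boundedly to $r_x(wz)$. So the a.c.\ part of the spectral measure at $x$ is $\rho_x(e^{-i\lambda}z)\,d\lambda/2\pi$, and its mean mass is $\P(|r_x|<1)$. Therefore {\em if $|r_x|<1$ a.s.\ for all $x$, then a.s.\ the spectrum of $U_\omega$ is purely a.c.\ and equal to $S^1$.}

\begin{thm}[Finite volume criterion]\label{crit}
Let $0<\alpha\leq1$. There is $\kappa=\kappa(d,\alpha)$, and for every integer $\beta\geq1$ there are integers $\gamma>\beta$, $q$ and $n_0$, depending only on $d,\alpha,\beta$, with the following property. Let $S\in\cS_W$. Suppose that for one integer $n\geq\max(n_0,W)$ and all $x$, writing $\rho^*_x=\rho_x^{n^\gamma}$,
\begin{gather}
\E\,(\rho_x^*+n^{-q})^{-\alpha}\leq n,\label{ha}\\
\P\Big(|\rho^n_x-\rho^*_x|<\rho^*_x/100\ \mbox{ and }\ |\rho^{n^\beta}_x-\rho^*_x|<n^{-\kappa}\rho^*_x\Big)\geq1-n^{-q}.\label{hb}
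\end{gather}
Then $|r_x|<1$ a.s.\ for all $x$. In particular, the spectrum of $U_\omega$ is a.s.\ purely absolutely continuous.
\end{thm}

The proof is in Section 5. We first draw the consequences.

\medskip\noindent{\bf Definition:} {\em We call $S\in\cS_W$ a regular metal if, for some $\alpha\in\,]0,1]$ and every $q$,}
\begin{equation}\label{reg}
\sup_x\E\,\rho_x^{-\alpha}<\infty,\qquad \sup_x\P\big(|\rho^n_x/\rho_x-1|>n^{-\alpha}\big)=O(n^{-q}).
\end{equation}

\begin{thm}[Stability]\label{stab}
Let $S$ be a regular metal. For every $W'$ there is $\eps>0$ such that $D_\omega S'$ has a.s.\ purely a.c.\ spectrum for all $S'\in\cS_{W'}$ with $\|S'-S\|<\eps$.
\end{thm}
\pf Take $\beta\geq(\kappa+1)/\alpha$, and then $n$ large. Outside an event of probability $n^{-2q}$, $\rho_x$ exceeds a fixed negative power of $n$, and $\rho^n_x,\rho_x^{n^\beta},\rho_x^{n^\gamma}$ approximate $\rho_x$ with relative errors $n^{-\alpha},n^{-\kappa-1},n^{-\kappa-1}$. By (\ref{frac}) and the resolvent identity, replacing $S$ by $S'$ changes $G^Q_{xx}$ by a quantity whose moment of order $1/4$ is at most $C|Q|^2\|S'-S\|^{1/4}$. For small $\eps$, the three densities of $S'$ therefore approximate $\rho_x$ with twice these errors, outside an event of probability $2n^{-2q}$. This gives (\ref{ha}) and (\ref{hb}) for $S'$. \ep

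\begin{cor}[Mobility edges]\label{edge}
Let $S\in\cS_W$ be a norm limit of matrices $S_k\in\cS_W$ for which $D_\omega S_k$ has singular spectrum with positive probability. Then $S$ is not a regular metal.
\end{cor}
{\bf Remarks:}\\
i) So at a mobility edge one of two things happens. Either $\sup_x\E\rho_x^{-\alpha}=\infty$ for every $\alpha>0$. Or, for every $\alpha>0$ and infinitely many $n$, the phases beyond distance $n$ change some $\rho_x$ by a relative amount $n^{-\alpha}$, with probability at least a power of $1/n$.\\
ii) One expects (\ref{reg}) throughout the metallic phase. An estimate of the same kind is proposed in \cite{g} for the weakly disordered Anderson model. We do not prove (\ref{reg}) for any $S$, nor the converse of Theorem \ref{crit}. We also do not exclude that the spectrum at a mobility edge is a.c.\ with an irregular density.\\
iii) The symmetry of $S$ is essential to the proof. The tensor product model of \cite{hjs} is not covered.

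\medskip
Next let $\Delta$ be the adjacency matrix of $\Z^d$, and let $v_x$ be independent standard Cauchy variables. The phases $z_x=(v_x-i)/(v_x+i)$ are uniform. For $\lambda>0$ put $h=(\Delta-E)/\lambda$ and $S(E,\lambda)=(h-i)(h+i)^{-1}$.

\begin{cor}\label{lloyd}
If $S(E_0,\lambda_0)$ is a regular metal, there is $\eps>0$ such that for $|\lambda-\lambda_0|<\eps$ the spectrum of $\Delta+\lambda v$ in $]E_0-\eps,E_0+\eps[$ is a.s.\ purely absolutely continuous.
\end{cor}

Finally, the criterion does hold for some band matrices. Let $F_m$ be the Fourier matrix of $(\Z/m\Z)^d$. Identify $\Z^d\times(\Z/m\Z)^d$ with $\Z^d$ by cutting the latter into blocks of side $m$.

\begin{prop}\label{ex}
For every $S_1\in\cS_{W_1}$ and all large $m$, the matrix $S_1\otimes F_m$ satisfies the hypotheses of Theorem \ref{crit}.
\end{prop}
These two statements are proved in the Appendix.

\section{Closing a Network}

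A {\em network} is a complex symmetric contraction $A$ on $l^2(V)$, with $V$ finite. The restriction of $H^\cC$ to a finite set of open sites is an example. We regard $A$ as the upper left block of the symmetric unitary
\[
\begin{pmatrix}A&(1-AA^*)^{1/2}\\(1-A^*A)^{1/2}&-A^*\end{pmatrix},
\]
which we denote by the same letter. Real functions on $V$ are extended by zero. Put $T_a=1-|A_{aa}|^2$, $P_{ab}=|A_{ab}|^2$ for $a\neq b$, and $P_{aa}=0$. On $V$ define $\cL=T-P$ and $\Gamma=\cL^{-1}$. The quadratic form of $\cL$ is
\[
\cD(f)=\frac12\sum_{a,b}P_{ab}(f_a-f_b)^2,
\]
where the sum runs over all sites of any symmetric unitary extension.

An {\em $(M,\delta)$-network} is one with $\cL>0$, $\Gamma_{aa}\leq M$, and $\Gamma_{ab}\leq\delta$ for $a\neq b$. The entries of $\Gamma$ are non negative and decrease when $V$ is restricted. Moreover
\[
\Gamma=T^{-1}+T^{-1}(P+P\Gamma P)T^{-1}.
\]
Thus $T_a\geq1/M$ and $P_{ab}\leq\Gamma_{ab}$. Estimating the norm of $v^{1/2}\Gamma v^{1/2}$ gives, for $v\geq0$,
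\begin{equation}\label{hardy}
\sum_av_af_a^2\leq(M\|v\|_\infty+\delta\|v\|_1)\,\cD(f).
\end{equation}
Inequalities between matrices are meant as forms, on the smaller index set. We write $\Gamma'\approx_\eps\Gamma$ for $(1-\eps)\Gamma\leq\Gamma'\leq(1+\eps)\Gamma$. If a second network has $\Gamma'\leq2\Gamma$ and $P'_{ab}\leq\lambda$, the formula for $\Gamma'$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{off}
\Gamma'_{ab}\leq12M^3(\lambda+\delta),\qquad a\neq b.
\end{equation}

By (\ref{res}), closing a set $I\subset V$ adds to the unitary, on the remaining sites, the matrix
\begin{equation}\label{close}
\Delta_I=Y(\zeta_I^{-1}-A_{II})^{-1}Y^T,\qquad Y=A_{I^cI}.
\end{equation}
The result is again a symmetric unitary, so $\|\Delta_I\|\leq2$. Also $\E\Delta_I=0$. Primes will refer to the network after closing.

\begin{lem}\label{one}
Close one site $x$, with $T_x>0$. Then $\E\cL'$ is the Schur complement of $\cL$ on $V\setminus\{x\}$, and $X=\cL'-\E\cL'$ satisfies
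\[
|\langle f,Xg\rangle|\leq\frac8{T_x}\sqrt{\cV_x(f)\cV_x(g)},\qquad\cV_x(f)=\min_s\sum_aP_{ax}(f_a-s)^2 .
\]
\end{lem}
\pf Here $\Delta_I=wuu^T$, with $u_a=A_{ax}$ and $w=z_x/(1-z_xA_{xx})$. We have $\E w=0$, $\E|w|^2=1/T_x$ and $|w|\leq2/T_x$. So $\E|A'_{ab}|^2=|A_{ab}|^2+P_{ax}P_{xb}/T_x$, which is the first claim. Further,
\[
-X_{ab}=2\,\mbox{Re}(w\bar A_{ab}u_au_b)+(|w|^2-1/T_x)P_{ax}P_{bx}.
\]
By unitarity the rows of this matrix sum to zero, so we may subtract constants from $f$ and $g$. Now use $\|A\|\leq1$ and $\|u\|^2=T_x$. \ep

Closing a site with $T_x=0$ changes nothing. A minimum of linear functions is concave, so if all sites except $a$ are closed, one after another, then
\begin{equation}\label{jensen}
\E\,T'_a\leq\min\{\cD(f):f_a=1\}.
\end{equation}
When $\cL>0$, the right side is $1/\Gamma_{aa}$.

\subsection{Closing Many Sites}

We use Freedman's inequality in the form given in \cite{t}. Consider a martingale of symmetric $N\times N$ matrices started at $0$, with increments of norm at most $b$ and predictable quadratic variation at most $v$. Its norm reaches $s$ with probability at most $2N\exp(-s^2/(2v+bs))$.

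From now on $M$, $K$ and $\mu$ are larger than a constant depending on $d$.

\begin{lem}\label{rigid}
Let $|V|\leq e^M$, $\eps\leq M^{-24}$ and $c\leq\eps^8$. Suppose $\sum_{b\in V}P_{ab}^2\leq c$ for all $a\in V$. Suppose also $\Gamma\approx_{1000\eps}\Theta$, where $\Theta_{aa}\leq M$ and $0\leq\Theta_{ab}\leq\eps c$ for $a\neq b$. Fix $V'\subset V$ and close $V\setminus V'$. With probability at least $1-e^{-M}$, for all $a\in V'$,
\[
\Gamma'\approx_\eps\Gamma,\qquad\sum_{b\in V'}P'^{\,2}_{ab}\leq\sum_{b\in V'}P_{ab}^2+\eps^{1/4}c,\qquad|A'_{aa}-A_{aa}|\leq\eps .
\]
\end{lem}
\pf Close the sites in uniformly random order. At step $s$ the site $x$ is chosen among $n_s$ sites, and $\sum_s1/n_s\leq2M$. Let $X_s$ be the matrix of Lemma \ref{one} at that step. By induction, the current Laplacian $\cL_t$ is the Schur complement of $\cL+\sum_{s\leq t}X_s$.

Put $\hat X_s=\cL^{-1/2}X_s\cL^{-1/2}$. Stop as soon as $\|\sum\hat X_s\|>\eps/2$, or some $\sum_bP^2_{ab}$ exceeds $2c$. Before that time $\Gamma_t\approx_\eps\Gamma$, $\cD_t\leq2\cD$, $T_x\geq1/2M$ and $|w|\leq4M$. By (\ref{hardy}) and the definition of $\cV_x$,
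\[
\cV_x(f)\leq8M\sqrt c\,\cD(f),\qquad\sum_x\cV_x(f)\leq4\cD(f).
\]
Lemma \ref{one} then gives $\|\hat X_s\|\leq CM^2\sqrt c$ and $\|\hat X_sg\|^2\leq CM^3\sqrt c\,\cV_x(\cL^{-1/2}g)$. Averaging over $x$ bounds the quadratic variation by $CM^4\sqrt c$. As $\sqrt c\leq\eps^4$, the norm reaches $\eps/2$ with probability less than $e^{-M^2}$.

The martingale $A_{aa}$ has increments at most $CM\sqrt c$ and quadratic variation at most $CM^3c$. It is treated in the same way.

Now fix $a$, and follow $\sum_bP_{ab}^2$ until $a$ is closed. We do this twice: with $b$ running over all the open sites of $V$, and with $b$ running over $V'$. Put $q_x=\sum_{b\in V}P_{ab}P_{bx}\leq2c$. The entries of $P$ are at most the off-diagonal entries of $\Gamma_t$. So for the row $u=(P_{ab})_b$,
\begin{equation}\label{cubic}
\sum_xP_{ax}q_x\leq\langle u,\Gamma_tu\rangle-\sum_b(\Gamma_t)_{bb}u_b^2\leq CM\eps\|u\|_2^2+2\eps c\leq CM\eps c .
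\end{equation}
For complex numbers $A$ and $y$,
\[
|A+y|^4\leq|A|^4+4|A|^2\mbox{Re}(\bar Ay)+8|A|^2|y|^2+3|y|^4 .
\]
Apply this with $y=wA_{ax}A_{bx}$ and sum over $b$. The linear term has mean zero and modulus at most $CM(cP_{ax}q_x)^{1/2}$. The last two terms add up to at most $CM^2P_{ax}q_x+CM^4cP_{ax}^2$.

By (\ref{cubic}), the increase of our sum is thus at most a drift $CM^5\eps c$ plus a martingale with increments at most $CM^4c^{5/4}$ and quadratic variation at most $CM^9\eps c^2$. It reaches $\eps^{1/4}c$ with probability less than $e^{-M^2}$. A union bound over $a$ shows that, with the stated probability, we never stop and all the conclusions hold. \ep

We record one special case. Take an $(M,\delta)$-network with $|V|\leq e^M$ and $\delta\leq M^{-240}$, and use $\Theta=\Gamma$, $\eps=\delta^{1/10}$, $c=\delta^{9/10}$. By (\ref{off}), closing any fixed set gives, with probability at least $1-e^{-M}$,
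\begin{equation}\label{simple}
\Gamma'\approx_{\delta^{1/10}}\Gamma,\qquad\Gamma'_{ab}\leq\delta^{1/3}\quad(a\neq b),\qquad|A'_{aa}-A_{aa}|\leq\delta^{1/10}.
\end{equation}

The next lemma closes a few sites about which nothing is known.

\begin{lem}\label{defect}
Let $M\leq K^{1/5}$. Consider a network on a disjoint union $V\cup Z$, with $|Z|\leq K$, whose restriction to $V$ is an $(M,K^{-20})$-network. One can close an adaptively chosen set $E\subset V$, with $|E|\leq K^7$, and then close $Z$, so that with probability at least $1-e^{-K/5}$,
\[
\Gamma'\leq(1+K^{-1/2})\Gamma,\qquad\Gamma'_{ab}\leq1/K\quad(a\neq b).
\]
The set $E$ is closed in batches. When a batch is chosen, each of its sites is joined to $Z$ by an entry of modulus at least $e^{-K}$.
\end{lem}
\pf On $V$ we have $|A_{aa}|\leq1-1/2M$ and $|A_{ab}|\leq K^{-10}$. If $E\subset V$ and $|E|\leq K^7$, the inverse in (\ref{close}) for $I=E$ has norm at most $4M$. So closing $E$ changes the entries on $V\setminus E$ by at most $4MK^{-13}$. For each batch below, the inverse therefore still has norm at most $4M$, and the off-diagonal entries on $V$ are at most $2K^{-10}$.

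For the current network put
\[
Y=A_{Z^cZ},\qquad g=e^{-K}+Y^*Y=e^{-K}+1-A_{ZZ}^*A_{ZZ},\qquad\tau_a=\|Y_ag^{-1/2}\|^2,
\]
where $Y_a$ is a row of $Y$. Then $\sum_a\tau_a\leq K$. A round consists of closing $I=\{a\in V:\tau_a>K^{-2}\}$. This set has at most $K^3$ sites, and each is joined to $Z$ as claimed. After the round,
\[
Y'_a=Y_a+A_{aI}(\zeta_I^{-1}-A_{II})^{-1}Y_I ,
\]
so $\|Y'_ag^{-1/2}\|\leq2/K$ for every remaining $a\in V$. If $g'\geq g/2$ we stop, and then $\tau'_a\leq8K^{-2}$ on $V$.

Since $A_{ZZ}$ is a martingale, $\E g'\leq g$. We have $\log y\leq y-1$ always, and $\log y\leq y-1-1/6$ for $y\leq1/2$. Applying this to the eigenvalues of $g^{-1/2}g'g^{-1/2}$ gives
\[
\E\log\det g'\leq\log\det g-\P(\mbox{we do not stop})/6 .
\]
But $\log\det g$ stays in an interval of length $K(K+1)$. From any state we therefore stop within $13K^2$ rounds with probability at least $1/2$. So we stop within $13K^3$ rounds with probability at least $1-2^{-K}$, and we give up otherwise. In both cases $|E|\leq K^7$.

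Now close $Z$. By (\ref{frac}), the inverse $J$ in (\ref{close}) has norm at most $e^{K/2}$, except with probability $CK^2e^{-K/4}$. The rows of $\Delta_Z$ then satisfy
\[
\|(\Delta_Z)_a\|^2\leq\tau_a\|g^{1/2}JY^T\|^2\leq\tau_a\big(\|\Delta_Z\|^2+e^{-K}\|J\|^2\big)\leq40K^{-2},\qquad a\in V\setminus E .
\]
For any closed set $I$, put $v_a=\|(\Delta_I)_a\|^2+\sum_{x\in I}P_{ax}$. Then $\|v\|_1\leq5|I|$. For $f$ vanishing on $I$, the triangle inequality gives
\[
\cD(f)^{1/2}\leq\cD'(f)^{1/2}+2\Big(\sum_av_af_a^2\Big)^{1/2}.
\]
For both $I=E$ and $I=Z$ we have $v_a\leq CK^{-2}$ on $V\setminus E$. So (\ref{hardy}) gives the first conclusion. As $P'_{ab}\leq CK^{-2}$, (\ref{off}) gives the second. \ep

\subsection{Range and Thinning}

We say that $H$ has {\em range} $\xi$ if $|H_{xy}|\leq e^{\xi-|x-y|/\xi}$ for all $x,y\in\Z^d$. Its entries are then at most $e^{-\xi^2}$ beyond distance $\xi^4$. The matrix $S$ has range $W$.

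Give the sites of $\Z^d$ independent marks, uniform in $[0,1]$, except that the origin gets the mark $0$. Let $\cM(r)$ be the set of $x$ whose mark is the smallest in $Q(x,r)$. This is Mat\'ern's hard core process. It decreases with $r$, it contains $0$, and its points are more than $r$ apart. The next two lemmas are proved in the Appendix.

\begin{lem}\label{boost}
Let $\mu\geq W$, $|\cC|\leq e^\mu$ and $\xi\geq\mu^3$. Suppose that for $x,y\in\cC$ we have $|H^\cC_{xy}|\leq e^{20\mu}$, and $|H^\cC_{xy}|\leq e^{-20\mu}$ if $|x-y|\geq\xi$. Then $H^\cC$ has range $\xi$.
\end{lem}

\begin{lem}\label{range}
Fix the phases on $\cC$, and let $H^\cC$ have range $\mu\geq W$. Let $V$ be a set of open sites with $|\cC\cup V|\leq e^\mu$. Let $\cX\subset V$ and $h\geq\mu^3$ be such that every sequence in $\cX$ with steps at most $\mu^3$ has diameter less than $h$. Close all sites of $V$ except those in $\cM(r)\setminus\cX$. With probability at least $1-e^{-\mu}$ over marks and phases, the new matrix has range $(rh)^{d+3}$.
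\end{lem}

Suppose that a network on $V\subset\Z^d$ satisfies the Sobolev inequality
\begin{equation}\label{sob}
\|f\|^2_{2d/(d-2)}\leq K\cD(f).
\end{equation}
Nash's argument \cite{cks} gives $(e^{-t\cL})_{ab}\leq C(K/t)^{d/2}$. Suppose also that $\sum_{b:|b-a|>R}P_{ab}\leq\sigma$ for all $a$. Up to time $k/10$, the walk generated by $-\cL$ makes more than $k$ jumps, or a jump longer than $R$, with probability at most $e^{-k}+k\sigma$. Integrating in time, we get
\begin{equation}\label{nash}
\Gamma_{ab}\leq CK^{d/2}k^{-1/2}+k^2\sigma\qquad\mbox{if }|a-b|>kR .
\end{equation}

\begin{lem}\label{thin}
Let $\max(M,W)\leq K\leq e^M$, and let $H^\cC$ have range $K$. Let $V$ be a set of open sites with $|\cC\cup V|\leq e^M$, on which $H^\cC$ is an $(M/2,M^{-240})$-network satisfying (\ref{sob}). There is $r=r(K,M)$, with
\[
120d\leq\log r/\log K\leq(2\log K/\log M)^C,
\]
such that closing $V\setminus\cM(r)$ gives an $(M,K^{-20})$-network with $\Gamma'\leq(1+M^{-2})\Gamma$, with probability at least $1-e^{-M/2}$.
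\end{lem}
\pf Put $r_0=K^{120d}$, $\xi_j=r_j^{2d+6}$ and $r_{j+1}=\xi_j^8$. Let $V_0=V$ and $V_j=V\cap\cM(r_j)$ for $j\geq1$. By Lemma \ref{range} with $\mu=K$, closing $V\setminus V_j$ gives range $\xi_j$, except with probability $e^{-K}$. As long as $\Gamma_j\leq2\Gamma$, the network on $V_j$ satisfies (\ref{sob}) with constant $2K$. By (\ref{nash}), distinct $a,b\in V_{j+1}$ then satisfy
\begin{equation}\label{far}
(\Gamma_j)_{ab}\leq K^{-120},\qquad(P_j)_{ab}\leq e^{-\xi_j^2}.
\end{equation}

Suppose $V_j$ carries an $(M,\delta)$-network, with $K^{-20}\leq\delta\leq M^{-240}$. Apply Lemma \ref{rigid} to the next $205$ steps, with $\eps=\delta^{1/10}$ and with $\Theta$ the restriction of $\Gamma_j$. Start with $c=\delta^{9/10}$. After the first step, the hypothesis on $\Theta$ follows from (\ref{far}). Also by (\ref{far}), each step allows us to replace $c$ by $\delta^{1/50}c$. We end with $c=\delta^5$, so (\ref{off}) shows that $V_{j+205}$ carries an $(M,\delta^2)$-network.

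Starting from $\delta=M^{-240}$, we reach $K^{-20}$ after $J\leq205\log_2(2\log K/\log M)$ steps. The errors in $\Gamma$ and the probabilities of failure add up to less than claimed, and we take $r=r_J$. If $K<M^{12}$, we run the argument with $M^{13}$ in place of $K$, so that $J\geq1$. \ep

\section{Proof of the Finite Volume Criterion}

Fix a large integer $p=p(d)$. No constant $C$ below depends on $p$. A {\em scale} is a pair of integers $(R,M)$, and we put $L=R^p$. The next scale is
\[
R'=L^{\lceil\log L/\log M\rceil^p},\qquad M'=L,\qquad L'=R'^{\,p}.
\]
Partition $\Z^d$ into {\em boxes} $B$ of side $L$, and write $jB$ for the concentric cube of side $jL$.

A {\em probe set} is a random set $\Lambda\subset\Z^d$, constructed from the phases and from marks, with two properties. First, whether $x\in\Lambda$ depends only on the variables in $Q(x,L)$. Second, let $\cF$ be generated by these marks, by $\Lambda$ and by the phases off $\Lambda$; given $\cF$, the phases on $\Lambda$ are independent and uniform. Write $H[Q]=H^{Q\setminus\Lambda}$. By subharmonicity in the phases on $\Lambda$, (\ref{frac}) gives
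\begin{equation}\label{frac2}
\E\,|G^{Q\setminus\Lambda}_{xy}|^{1/2}\leq C .
\end{equation}
A box $B$ is {\em good} if the following hold.
\begin{itemize}
\item[(G1)] For every rectangle $Q\subset7B$, $H[Q]$ has range $R^{1/4}$.
\item[(G2)] On $\Lambda\cap3B$, $H[7B]$ is an $(M,M^{-300})$-network.
\item[(G3)] Every cube of side $R$ in $3B$ contains a probe. Any two probes of $3B$ at distance at most $2R$ are joined by a chain of probes that stays within $10R$ of them and has $|H[7B]_{ab}|^2\geq1/R$ at each step.
\end{itemize}
This depends only on the variables in $9B$. The probe set is {\em admissible} if $M$ is large,
\[
(\log L)^{4p^2}\leq M,\qquad\max(M^{300},W^4)\leq R,
\]
and each box is bad with probability at most $L'^{-2d}$. If $0\in\Lambda$ and its box is good, we say that {\em the origin is good}, and $\Gamma_{00}$ refers to the network in (G2).

\subsection{From One Scale to the Next}

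\begin{prop}\label{step}
An admissible probe set $\Lambda$ contains a probe set $\Lambda'$ that is admissible at the next scale and satisfies $\Lambda'\cap Q(0,L)\subset\{0\}$. Outside an event of probability $1/M$, a good origin stays good and $\Gamma'_{00}\leq(1+1/M)\Gamma_{00}$.
\end{prop}
\pf Put $K=L^{1000d}$, take $r=r(K,10M)$ from Lemma \ref{thin}, and let $s=r^{8d+24}$. Let $\cX$ be the set of sites within distance $s$ of a bad box. With new marks, define
\[
\Lambda'=(\Lambda\cap\cM(r))\setminus\cX .
\]
For large $p$, every power $r^C$ used below is smaller than $R'^{1/4}$. In particular $\Lambda'$ is a probe set at the next scale.

Fix a box $B'$ of side $L'$. Since $\log L'\leq(\log L)^{p+2}$, we have $|9B'|\leq e^M$. We show that $B'$ is good with probability at least $1-e^{-\sqrt M}$. This gives admissibility, because the following scale has $\log L''\leq(\log L)^{(p+2)^2}$. A quantity is called negligible if it is at most $e^{-R^{1/3}}$.

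\medskip\noindent{\em Step 1: range.} By independence of distant boxes and by (\ref{frac2}), outside an event of probability $2e^{-M}$ there are at most $L$ bad boxes in $9B'$, and $\|G^{Q\setminus\Lambda}\|\leq e^{CM}$ for all rectangles $Q\subset7B'$. We condition on $\cF$ and assume this.

If $B$ is good and $x\in5B$, then (G1) and (\ref{res}) show that $H[Q]_{xy}-H[Q\cap7B]_{xy}$ is negligible for all $y$. So the row of $x$ is negligible beyond distance $R$.

For a general $x\in Q$, choose a cube $Q_x$ centred at $x$, of radius at most $CL^2$, whose boundary is at distance more than $L$ from the bad boxes. Let $|y-x|\geq L^3$, and compare $H[Q]_{xy}$ with $H[Q\cap Q_x]_{xy}$ by (\ref{res}). The second entry is negligible by (\ref{ward}) and the decay of $S$. In each term $H[Q\cap Q_x]_{xv}z_vH[Q]_{vy}$, the first factor is negligible for the same reason if $v$ is further than $L$ from $Q_x$. Otherwise $v$ lies in a good box and the last factor is negligible. Lemma \ref{boost}, with $\mu=R^{1/4}$, now shows that every $H[Q]$ has range $L^3$.

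\medskip\noindent{\em Step 2: the large network.} Let $V$ be the set of probes in the good boxes of $5B'$, and let $Z$ be the other probes of $5B'$. Then $|Z|\leq L^{d+1}$. Consider the network $H[7B']$ on $V$.

Cut the boxes into cells of side $R$. For $f$ supported in $V$, define $F$ on each cell as the value of $f$ at a chosen probe of the cell, or as $0$ if there is none. If one of two adjacent cells lies in a good box of $5B'$, we compare their values along the chain given by (G3). Otherwise $F$ vanishes on both. Hence
\begin{equation}\label{poinc}
\sum|\nabla F|^2+\sum_{a\in V}|f_a-F(\mbox{cell of }a)|^2\leq R^C\cD(f).
\end{equation}
The Sobolev inequality of $\Z^d$ gives (\ref{sob}) with constant $R^C$. For large $p$, (\ref{nash}) gives $\Gamma_{ab}\leq1/R$ when $|a-b|>L$.

Let $b$ lie in a good box $B$. By the maximum principle, $\Gamma_{\cdot b}$ exceeds the Green function of $V\cap3B$ by at most $1/R$. By Step 1, that Green function is bounded by the one in (G2), up to a negligible error. So $V$ carries a $(2M,3M^{-300})$-network, and $\Gamma_{00}$ has grown by at most $2/R$.

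\medskip\noindent{\em Step 3: closing.} First close $V\setminus\cM(r)$ by Lemma \ref{thin}. Then close $E$ and $Z$ by Lemma \ref{defect}.

We claim that $E\subset\cX$. Apply Lemma \ref{range} to the original $V$, with $\mu=K^8$ and $h=K^{32}$, and with each set of at most $K^7$ sites as the excluded set. By a union bound, except with probability $e^{-K}$, all the resulting matrices have range $r^{2d+6}$. So whenever a batch is chosen, the entries beyond distance $s$ are smaller than $e^{-K}$. This proves the claim.

Finally close the remaining sites of $V\cap\cX$, using (\ref{simple}) with $\delta=1/K$. Call the resulting matrix $\tilde H$. Its open sites in $5B'$ are exactly $V'=\Lambda'\cap5B'$. They carry a $(4M,K^{-1/3})$-network, whose Green function is at most $1+1/2M$ times that of Step 2.

\medskip\noindent{\em Step 4: (G1) and (G2).} Apply Lemma \ref{range} with $\mu=K$, $h=s^{d+1}$ and the excluded set $\cX$. Except with probability $e^{-M}$, the matrix $\tilde H$ and all the $H^{Q\setminus\Lambda'}$, for rectangles $Q\subset7B'$, have range $\xi=(rh)^{d+3}$. This gives (G1).

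To pass from $\tilde H$ to $H^{7B'\setminus\Lambda'}$ we close a set $I\subset7B'\setminus5B'$. By unitarity and $\E\Delta_I=0$,
\[
\E\|(\Delta_I)_a\|^2=\sum_{x\in I}|\tilde H_{ax}|^2 .
\]
So, except with probability $e^{-M}$, the rows of the probes within $L'/2$ of $3B'$ change negligibly. This gives (G2) and the bound on $\Gamma'_{00}$. Note also that $\P(0\in\cX)\leq(3s)^dL'^{-2d}$.

\medskip\noindent{\em Step 5: (G3).} Put $\ell=\xi^4$. Every cube of side $\ell$ in $5B'$ contains $\sqrt\ell$ probes of $V\setminus\cX$ that are more than $2r$ apart. Except with probability $e^{-M}$, every such cube therefore meets $V'$. Extend a function $f$ on $V'$ to $V$ with least energy. Step 3 and (\ref{poinc}) give
\begin{equation}\label{poinc2}
\sum_{a,b\in V',\ |a-b|\leq3\ell}(f_a-f_b)^2\leq\ell^C\tilde\cD(f),
\end{equation}
where $\tilde\cD$ is the form of $\tilde H$.

Fix $x\in3B'$. Join $a,b\in V'\cap Q(x,R')$ when $|\tilde H_{ab}|^2\geq2/R'$, and let $U$ be a connected component. Let $n(t)$ be the smaller of the numbers of probes of $Q(x,t)$ inside and outside $U$. Let $b(t)$ be the number of pairs of probes of $Q(x,t)$, at distance at most $3\ell$, that are separated by $U$.

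Assign to each site of $Q(x,t)$ a nearest probe of that cube. The isoperimetric inequality in a cube gives $b(t)\geq n(t)/(\ell^Ct)$. Next let $\chi$ equal $1$ on $Q(x,t)$, vanish off $Q(x,2t)$, and have Lipschitz constant $1/t$. Inserting $\chi1_U$ and $\chi1_{U^c}$ in (\ref{poinc2}) gives
\[
b(t)\leq\ell^Ct^{-2}n(3t)+1/2
\]
for $t$ between $\ell$ and any fixed power of $\ell$, when $p$ is large. The term $1/2$ accounts for the entries below the threshold and for those beyond distance $\ell$.

Since $b(t)$ is an integer, $n(t)\geq1$ implies $n(3t)\geq\ell^{-C}t\,n(t)$. Take $t=\ell^{2C}$ and iterate $2d+1$ times. We get $n(3^{2d+1}t)\geq t^{d+1/2}$, which exceeds the volume. So $n(t)=0$. Hence all probes of $Q(x,t)$ are connected inside $Q(x,R')$. Moving $x$ along a lattice path gives (G3). \ep

\subsection{The First Scale}

We now derive an admissible probe set from the hypotheses on the local density of states.

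\begin{prop}\label{start}
For suitable $\kappa,\gamma,q,n_0$, the hypotheses of Theorem \ref{crit} yield an admissible probe set for which the origin is good with probability at least $1/2$.
\end{prop}
\pf All the lengths below will be at most powers of $n$ that depend only on $d,\alpha,\beta$. At the end we choose $\gamma$ with $n^\gamma\geq7L$, then $q$ large, and then $n_0$ large. Put $\eta=n^{-\alpha q/3}$. A star refers to the cube $Q(x,n^\gamma)$.

\medskip\noindent{\em Step 1: from densities to reflection coefficients.} For half of the values of $z_x$ we have $\rho_x^*\leq T_x^*$. So (\ref{ha}) gives $\P(T_x^*\leq\tau)\leq4n\tau^\alpha$ for $\tau\geq n^{-q}$. Outside an event of probability $\eta/2$, therefore, $T^*_x>n^{-q/2}$ and the set of $z_x$ violating the inequalities in (\ref{hb}) has measure at most $T^*_x/100$. As $\rho^*_x\leq4/T_x^*$, that set has mass at most $1/25$ for the probability density $\rho^*_x$.

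Let $(m,\theta)$ be $(n,1/100)$ or $(n^\beta,n^{-\kappa})$, and let $s=|r_x^*-r_x^m|/|1-\bar r_x^mr_x^*|$. By M\"obius invariance, under the density $\rho_x^*$ the ratio $\rho_x^m/\rho_x^*$ has the law of $(1-s^2)/|1-sz|^2$ with $z$ uniform. This is at most $1-s$ on a third of the circle. Hence $s\leq\theta$, and so $|r^*_x-r^m_x|\leq2\theta T^m_x$. It follows that
\begin{equation}\label{tail}
\P(T^n_x<\tau)\leq8n\tau^\alpha+\eta .
\end{equation}
By the martingale property, it also follows that for $Q(x,m)\subset Q\subset Q(x,n^\gamma)$,
\begin{equation}\label{conv}
\E\big(|r^Q_x-r^m_x|-2\theta T^m_x\big)_+\leq\eta .
\end{equation}

\medskip\noindent{\em Step 2: the probes, and (G1).} Fix a box $B$. Let $\Lambda_-=\cM(2n)$ and $\xi_1=(2n^4)^{d+3}$. By Lemma \ref{range} with $\cC=\emptyset$ and $\mu=n$, each $H^{Q\setminus\Lambda_-}$, for a rectangle $Q\subset7B$, has range $\xi_1$, except with probability $e^{-n}$.

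Choose an integer $\nu=\nu(d,\alpha)$ such that $\tau=n^{-\nu}$ satisfies $8n\tau^\alpha\leq\xi_1^{-4d}$. Put $M=2/\tau$ and $\kappa=1000\nu$. Call $x\in\Lambda_-$ {\em weak} if $T^n_x<\tau$. With a second family of marks, let $\Lambda$ consist of the points of $\Lambda_-\cap\cM(n^\beta)$ that are not weak. Weakness does not involve the phases on $\Lambda_-$, so $\Lambda$ is a probe set. It contains $0$ with probability close to $1$.

Given $\Lambda_-$, its points are weak independently, each with probability at most $2\xi_1^{-4d}$ by (\ref{tail}). Except with probability $e^{-n}$, there is then no self-avoiding sequence of $n$ weak points in $7B$ with steps at most $\xi_1^3$. Lemma \ref{range}, with $\mu=\xi_1$ and $h=n\xi_1^3$, shows that each $H[Q]$ has range $\xi_2=(n^\beta h)^{d+3}$, except with probability $e^{-n}$. Put
\[
R_0=\max(\xi_2^4,M),\qquad R_1=R_0^{10d},\qquad t=R_1^{-2d/\alpha},\qquad R=\lceil t^{-300}\rceil .
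\]
This defines the scale $(R,M)$, and (G1) holds. In the rest of the proof, negligible means smaller than every power of $1/n$.

\medskip\noindent{\em Step 3: (G2).} Consider the network $H[7B]$ on $\Lambda\cap5B$, and a probe $a$ in it. Both $r^n_a$ and $r_a^{n^\beta}$ are known given $\cF$. Closing all the other probes of $7B$ turns $A_{aa}$ into $r_a^{7B}$. By (\ref{conv}) and Markov's inequality, outside an event of probability $2|7B|n^\kappa\eta$ we have, for all such $a$,
\[
\E(T^{7B}_a|\cF)\geq1/M,\qquad T_a-\E(T^{7B}_a|\cF)=\mbox{Var}(r_a^{7B}|\cF)\leq6n^{-\kappa}.
\]
By (\ref{jensen}), $\cL>0$ and $1/\Gamma_{aa}\geq\E(T^{7B}_a|\cF)$. In particular $\Gamma_{aa}\leq M$.

The Schur complement of $\cL$ on a pair $\{a,b\}$ has diagonal entry at most $T_a$. Its inverse is the corresponding block of $\Gamma$. Hence
\[
6n^{-\kappa}\geq T_a-\frac1{\Gamma_{aa}}\geq\frac{\Gamma_{bb}}{\Gamma_{aa}\Gamma_{bb}-\Gamma_{ab}^2}-\frac1{\Gamma_{aa}}\geq\frac{\Gamma_{ab}^2}{M^3}.
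\]
This gives (G2), even on $5B$.

\medskip\noindent{\em Step 4: exceptional sites.} For $x\notin\Lambda$, put $Q_x=Q(x,10R_0)$ and $\hat H=H[Q_x]$. Call $x$ {\em exceptional} unless
\begin{equation}\label{exc}
\sum_{y\notin Q_x\setminus\Lambda}|\hat H_{xy}|^2\geq t\quad\mbox{and}\quad|\hat H_{uv}|\geq t^3|\hat H_{ux}||\hat H_{xv}|\ \mbox{ for all }u,v\in Q(x,3R_0).
\end{equation}
By (\ref{ward}), the sum equals $2\,\mbox{Re}\,G_{xx}^{Q_x\setminus\Lambda}-1$. A positive harmonic function dominates the mean of its boundary values. So the sum is at least $\E(\rho_x^{Q_x}|\cF)$, and $\rho_x^{Q_x}$ is at least the mean of $\rho^*_x$ given the phases in $Q_x$. By Jensen's inequality and (\ref{ha}), the first condition fails with probability at most $2nt^\alpha$.

For the second condition, fix all variables except $z_x$. Then $\Lambda$ takes at most two values, and we treat each separately. Let $H^o$ be the matrix with $x$ open, and let $g=(1-z_xH^o_{xx})^{-1}$. Then $\hat H_{ux}=gH^o_{ux}$ and $\hat H_{uv}=g(c_0+c_1z_x)$, where
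\[
c_0=H^o_{uv},\qquad c_1=H^o_{ux}H^o_{xv}-c_0H^o_{xx}.
\]
Thus $|c_0|+|c_1|\geq|H^o_{ux}H^o_{xv}|$. Outside a set of $z_x$ of measure $Ct$, we have $|c_0+c_1z_x|\geq t(|c_0|+|c_1|)$ and $|g|\leq1/t$. These imply the inequality for the pair $u,v$.

A site is therefore exceptional with probability at most $R_0^{3d}t^\alpha$. This event depends only on the variables in $Q(x,11R_0)$. So, except with probability $e^{-n}$, a given cube of side $R_1$ does not contain $n$ exceptional sites that are more than $22R_0$ apart. We assume this for all such cubes in $5B$. Each then contains at most $n(45R_0)^d$ exceptional sites.

\medskip\noindent{\em Step 5: (G3).} Write $H=H[7B]$. By (\ref{res}) and the range $\xi_2$, the entries of $\hat H$ on $Q(x,3R_0)$ differ negligibly from those of $H$. By (\ref{exc}), a site $x\notin\Lambda$ that is not exceptional has an {\em anchor}: a probe $a$ within distance $R_0$ with $|H_{xa}|\geq t$. A probe is its own anchor. In particular, every cube of side $R_1/4$ near $3B$ contains a probe.

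Take a cube $Q$ of side $R_1$ centred in $3B$, and let $Q'$ be the sites of $Q$ further than $3R_0$ from its complement. Join two probes of $Q$ when $|H_{ab}|^2\geq1/R$. Let $U$ be a union of components, and let $f$ be the indicator of the sites anchored in $U$.

Suppose $f$ separates two neighbours $x,x'\in Q'$. By the definition of $\cS_W$, it separates two sites $y,y'\in Q(x,R_0/2)$ with $|S_{yy'}|\geq1/W$. Consider the entry $(y,y')$ of the identity
\[
[S,f]=(1-S\zeta)\,[H,f]\,(1-\zeta S).
\]
The terms involving sites outside $Q(x,R_0)$ are negligible. So $f$ separates some $u,v\in Q(x,R_0)$ with $|H_{uv}|\geq t$. If neither were exceptional, two applications of (\ref{exc}) would give $|H_{ab}|\geq t^{10}$ for their anchors. That is impossible, since exactly one of the anchors lies in $U$. Hence $x$ is within $R_0$ of an exceptional site.

So $f$ separates at most $R_0^{2d+1}$ pairs of neighbours in $Q'$. By the isoperimetric inequality, $f$ or $1-f$ is supported on at most $N=R_0^{5d}$ sites of $Q'$. This holds for every $U$. If each component anchored at most $N$ sites of $Q'$, some union would anchor between $N+1$ and $2N$ of them, which is impossible. So one component anchors all but $N$ sites of $Q'$.

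Suppose another component $U$ meets the concentric cube of side $R_1/2$. It has at most $N$ probes in $Q'$, and its edges have length at most $R_0$, so it lies in $Q'$. Then
\[
\cD(1_U)\leq N(3R_0)^d/R+\mbox{negligible}<1/M,
\]
which contradicts $\Gamma_{aa}\leq M$. Hence all probes of the smaller cube are connected inside $Q$. Moving $Q$ gives (G3).

\medskip
Altogether, $B$ is bad with probability at most $2|7B|n^\kappa\eta+e^{-n/2}$. The ratio $\log L/\log M$ is bounded in terms of $d,\alpha,\beta$, so $L'$ is at most a fixed power of $n$. For large $q$ and $n_0$, the probe set is admissible. \ep

\subsection{End of the Proof of Theorem \ref{crit}}

Start from Proposition \ref{start} and iterate Proposition \ref{step}. We obtain probe sets $\Lambda_k$, with $\sigma$-algebras $\cF_k$ and boxes $B_k\ni0$. On an event of probability at least $1/4$, the origin is good at every scale and $\Gamma_{00}\leq2M$, where $M$ belongs to the first scale. On that event, $s_k=H^{7B_k\setminus\Lambda_k}_{00}$ satisfies $|s_k|^2\leq1-1/2M$ for all $k$.

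When $0\in\Lambda_k$, we have $\E(r_0^Q|\cF_k)=H_{00}^{Q\setminus\Lambda_k}$. When the origin is good, the difference between this and $s_k$ tends to $0$ in probability as $k\to\infty$, uniformly in $Q\supset7B_k$. This follows from (\ref{res}), (G1) and (\ref{frac2}). Moreover $\E(r_0|\cF_k)\to r_0$ in $L^2$, because each $r_0^n$ is $\cF_k$-measurable for large $k$. Hence $\P(|r_0|<1)\geq1/4$.

Now let $x\neq y$ and $S_{xy}\neq0$. The block of $H^{Q\setminus\{x,y\}}$ on $\{x,y\}$ is a bounded martingale in $Q$. Its limit $A$ satisfies $\E\log|A_{xy}|\geq\log|S_{xy}|$, by subharmonicity. So $A_{xy}\neq0$ a.s., and
\[
r_x=A_{xx}+\frac{z_yA_{xy}^2}{1-z_yA_{yy}} .
\]
If $A$ is unitary, then $|r_x|=1$. If not, the mean of $|r_x|^2$ over $z_y$ equals $|A_{xx}|^2+|A_{xy}|^4/(1-|A_{yy}|^2)$, which is less than $1$. By analyticity, $|r_x|<1$ for almost every $z_y$. The same alternative holds for $r_y$.

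The graph of $S$ is connected, so the events $\{|r_x|<1\}$ all coincide a.s. Since $r_x$ does not depend on $z_x$, this common event is insensitive to each single phase. By the zero-one law it has probability $1$. \ep

\section{Appendix}

{\bf Proof of Lemma \ref{boost}:} Work on $l^2(\cC)$. Let $G_0$ be $G$ with its entries at distance at least $\xi$ removed, and put
\[
E=1-(1-\zeta S)G_0=(1-\zeta S)(G-G_0).
\]
The second expression gives $|E_{xy}|\leq e^{-18\mu}$. The first gives $|E_{xy}|\leq e^{C\mu-|x-y|/2W}$ for $|x-y|\geq2\xi$. So $E$ is at most $1/2$ in the submultiplicative norm $\sup_x\sum_y|E_{xy}|e^{|x-y|/\xi}$. In this norm $G=G_0(1-E)^{-1}$ and $S$ are at most $e^{C\mu}$. By (\ref{ward}), so is $H$. \ep

\noindent{\bf Proof of Lemma \ref{range}:} Work on $l^2(\cC\cup V)$, where $\|H\|\leq e^{2\mu}$ and $H_{VV}$ is a contraction. Remove the entries of $H$ beyond distance $\mu^3$, multiply by $1-e^{-\mu^2/2}$, and call the result $\tilde H$. Then
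\[
\|H-\tilde H\|\leq e^{-\mu^2/3},\qquad\|\tilde H_{VV}\|\leq1-e^{-\mu^2/2}/2 .
\]
Let $\zeta$ carry the phases being closed, so that $H'=(1-H\zeta)^{-1}H$. Define $\tilde H'$ likewise. We have
\[
H'-\tilde H'=(1-H\zeta)^{-1}(H-\tilde H)(1-\zeta\tilde H)^{-1}.
\]
By (\ref{frac}), the norms of both inverses have moments of order $1/2$ at most $e^{4\mu}$. Hence
\[
\E\|H'\|^{1/2}\leq e^{5\mu},\qquad\E\|H'-\tilde H'\|^{1/4}\leq e^{4\mu-\mu^2/12}.
\]

If all of $V$ is closed, $\tilde H'_{xy}$ is a power series in the phases, bounded by $e^{\mu^2}$. Each of its monomials is supported on the intermediate sites of a path from $x$ to $y$ with steps at most $\mu^3$. Leaving a set open deletes the monomials that meet it.

Such a path visits $V\setminus\cX$ in every shell of width $3h$ around $x$ that it crosses. If $|x-y|\geq(rh)^{d+3}$, it therefore visits $3\mu^2(2r+1)^d$ sites of $V\setminus\cX$ whose cubes of radius $r$ are disjoint and avoid the origin. These sites belong to $\cM(r)$ independently, each with probability $(2r+1)^{-d}$. By Parseval's identity,
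\[
\E|\tilde H'_{xy}|^2\leq e^{2\mu^2}e^{-3\mu^2}.
\]
Markov's inequality and Lemma \ref{boost} finish the proof. \ep

\noindent{\bf Proof of Corollary \ref{lloyd}:} The matrix $S(E,\lambda)$ is symmetric, translation invariant and norm continuous in $(E,\lambda)$. It decays exponentially, by the Combes--Thomas estimate. Its graph is connected, because that of $h=i(1+S)(1-S)^{-1}$ is. So near $(E_0,\lambda_0)$ it lies in a fixed $\cS_W$, and the proof of Theorem \ref{stab} gives $|r_x|<1$ a.s.

For $\eta>0$ write $(h+v+i\eta)^{-1}_{xx}=(v_x+\Sigma)^{-1}$, and put $r(\eta)=(\Sigma-i)/(\Sigma+i)$. This is bounded and holomorphic in each $v_y$ in the upper half plane. Averaging over the potential off a finite set $Q$ therefore sets $v_y=i$ there, that is, $z_y=0$. The identity
\[
1-D_\omega S=2i(v+i)^{-1}(h+v)(h+i)^{-1}
\]
shows that this average tends to $r^Q_x$ as $\eta\to0$. For almost every $E$, $r(\eta)$ has an a.s.\ limit, which must then be $r_x$.

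Thus, a.s., $\Sigma$ has a finite non real boundary value at almost every $E$ near $E_0$. The singular part of the spectral measure at $x$ is carried there by the exceptional null set. That set does not depend on $v_x$, so it a.s.\ has no mass, by spectral averaging \cite{sw}. \ep

\noindent{\bf Proof of Proposition \ref{ex}:} We have $S=S_1\otimes F_m\in\cS_n$ with $n=C_1m^d$, where $C_1$ denotes constants depending on $W_1$ and $d$. The path condition in the definition of $\cS_W$ gives (\ref{sob}) with constant $W^C$. So the Green function $\Gamma_1$ of the chain $|(S_1)_{xy}|^2$ is bounded.

The Green function of $|S_{xy}|^2$ is $1+(\Gamma_1-1)\otimes J$, where all entries of $J$ equal $m^{-d}$. On every cube $Q$, $S$ is therefore a $(2,C_1/n)$-network. Take $\alpha=1$ and $M=n^{1/300}$. By translation we may assume $x=0$. All the statements below hold with probability at least $1-Ce^{-M/2}$, for each cube $Q\ni0$ of side at most a fixed power of $n$.

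By (\ref{simple}), $r_0^Q=o(1)$, and so $\rho_0^Q=1+o(1)$. This gives (\ref{ha}) and the first inequality in (\ref{hb}). Next apply Lemma \ref{thin} with $K=n^{C+\kappa}$, and then (\ref{simple}) with $\delta=K^{-20}$. We get
\[
|r^Q_0-H_{00}^{Q\setminus\cM(r)}|\leq K^{-2}.
\]
By Lemma \ref{range}, $H^{Q\setminus\cM(r)}$ has range $n^k$, for an integer $k$ depending only on $d$. Take $\beta=5k$. By (\ref{res}), the entry $H_{00}^{Q\setminus\cM(r)}$ changes by less than $e^{-n}$ between $Q=Q(0,n^\beta)$ and $Q=Q(0,n^\gamma)$. This gives the second inequality in (\ref{hb}). \ep

\end{document}
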